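\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{notations}{Notations}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\renewcommand{\thesubsection}{\arabic{subsection}}
\def\N{{\mathbb N}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\CC{{\mathcal C}}
\def\DD{{\mathcal D}}
\def\RR{{\mathcal R}}
\def\UU{{\mathcal U}}
\def\YY{{\mathcal Y}}
\def\id{{\mathrm{id}}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{The space of commuting diffeomorphisms of the interval is homeomorphic to Hilbert space}
\author{Claude}
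\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the space of actions of $\Z^d$ on $[0,1]$ by orientation-preserving $\CC^\infty$ diffeomorphisms is homeomorphic to the separable Hilbert space. In particular, it is contractible and locally contractible. The proof approximates every action, continuously in the action, by actions assembled from finitely many flows and cyclic groups. For general groups the situation is the opposite one: every compact metrizable space is a retract of an open and closed subset of the space of $\CC^r$ actions of some finitely generated group, for all $r\ge1$.
\end{abstract}

Write $\DD^r$ for the group of increasing $\CC^r$ diffeomorphisms of $[0,1]$, with its $\CC^r$ topology. If $\Gamma$ is the fundamental group of a manifold $M$, the space $\Hom(\Gamma,\DD^r)$ consists of the holonomies of foliated $[0,1]$-bundles over $M$. Eynard \cite{Ey1} proposed to study its topology as a way into the topology of spaces of codimension one foliations, where the case $\Gamma=\Z^2$ governs the deformations of thickened torus leaves \cite{Ey2}. The corresponding problem for the circle goes back to Rosenberg (see \cite[Question 21]{Na2}).

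For $r=0$, the Alexander trick contracts $\Hom(\Gamma,\DD^0)$ for any $\Gamma$. For $r\ge1$ and $\Gamma=\Z^d$, earlier work concerns connectedness. Eynard \cite{Ey1} joined any two $\CC^2$ actions through $\CC^1$ actions. Navas \cite{Na1} proved path-connectedness in class $\CC^1$. Eynard-Bontemps and Navas proved it in class $\CC^{1+\mathrm{ac}}$ and obtained connectedness in class $\CC^2$ \cite{EN1,EN2}. In class $\CC^\infty$, Bonatti and Eynard-Bontemps \cite{BE} proved connectedness, and left open both path-connectedness and local connectedness. Our main result determines the space completely in that class.

\begin{theoremA}
For every $d\ge1$, the space $\RR=\Hom(\Z^d,\DD^\infty)$ is homeomorphic to the Hilbert space $\ell^2$. In particular, it is contractible, it is locally contractible, and it is a retract of $(\DD^\infty)^d$.
\end{theoremA}

Our second result shows that no statement of this kind holds for arbitrary groups.

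\begin{theoremB}
For every nonempty compact metrizable space $K$, there is a finitely generated group $\Gamma$ such that, for all $1\le r\le\infty$, the space $K$ is a retract of an open and closed subset of $\Hom(\Gamma,\DD^r)$.
\end{theoremB}

So $\Hom(\Gamma,\DD^r)$ may have a continuum of connected components, a component which is not path-connected, or a component which retracts onto any given finite connected complex.

We view $\RR$ as the set of commuting $d$-tuples in $(\DD^\infty)^d$. It is shown in \cite{BE} that actions which consist piecewise of flows and of iterates of single diffeomorphisms are dense in $\RR$. Such actions are easy to deform, so the real problem behind Theorem A is the following one.

\medskip
\emph{Can the approximating action be chosen to depend continuously both on the given action and on the required accuracy?}
\medskip

By the theorems of Szekeres and Kopell, an action has a well-defined slope in $\R\mathrm P^{d-1}$ between two consecutive flat fixed points (Lemma \ref{l:slope}). It is generated there by a vector field, but this field may fail to be $\CC^2$ \cite{Se} and is of no direct use. Instead, we take a word of moderate length which is close to the identity and form a truncated logarithm of it. This is a smooth vector field whose flow reproduces the action to very high order (Lemma \ref{l:generator}). If there is no suitable word, the slope is extremely close to a rational one (Lemma \ref{l:dirichlet}), and we use a cyclic group. The two constructions can be interpolated (Lemma \ref{l:model}). After cutting the action where it is almost flat, the approximations factor through an absolute neighborhood retract (Lemma \ref{l:data}), and Theorem A follows from criteria of Hanner and Toru\'nczyk. Theorem B is proved independently in the last section.

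\begin{remarks}
\begin{enumerate}[label=(\emph{\roman*})]
\item
The proof of Theorem A loses derivatives, so it says nothing about finite regularity. We do not treat actions on the circle.
\item
We do not claim that the groups of Theorem B are finitely presented. However, Lemma \ref{l:thurston} shows that $\Hom(F,\DD^r)$ is disconnected for Thompson's group $F$, which is finitely presented. The closest earlier result we know is that of Calegari \cite{Ca}, who prescribes sets of rotation numbers for actions on the circle by means of group relations.
\end{enumerate}
\end{remarks}

\begin{notations}
We put $\DD=\DD^\infty$. For $f=(f_1,\dots,f_d)\in\DD^d$ and $k\in\Z^d$, let $f^k=f_1^{k_1}\circ\dots\circ f_d^{k_d}$. We identify $\R^d$ with its dual using the Euclidean norm $|\cdot|$. Vector fields are identified with functions, and $\exp(t\xi)$ is the flow of $\xi$. The $\CC^r$ norm is $\|\cdot\|_r$, and the metric on $\DD^d$ is
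$$\dist(f,g)=\sum_{r\ge1}2^{-r}\min\bigl(1,\max_i\|f_i-g_i\|_r\bigr).$$
By \emph{interpolation} we mean the inequality $\|u\|_j\le C_r\|u\|_0^{1-j/r}\|u\|_r^{j/r}$ on $[0,1]$.

In Sections 1--4, the constants implicit in $\lesssim$, $\asymp$, $O(\cdot)$ and ``for $Q$ large'' depend only on $d$, on orders of differentiation, and on upper bounds for the parameters $T$, $\omega$ and for finitely many norms $\|f_i^{\pm1}\|_r$. In particular, they are locally uniform in $(\omega,f)$, and do not depend on the subinterval under consideration.
\end{notations}

\subsection{Components, blocks and slopes}

We start from the following classical result \cite{Sz,Ko}; see \cite{Na3} for a proof.

\begin{theorem}[Szekeres, Kopell]\label{t:SK}
A $\CC^2$ diffeomorphism of $[a,b)$ without fixed points in $(a,b)$ is the time-one map of a $\CC^1$ vector field on $[a,b)$. Every $\CC^1$ diffeomorphism of $[a,b)$ commuting with it belongs to the flow of this field.
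\end{theorem}

Let $f\in\RR$. A \emph{component} of $f$ is a connected component $J=(a,b)$ of the complement of the set of common fixed points. If $f_i$ is not the identity on $J$, it has no fixed point there. Otherwise some $c\in J$ would lie in the boundary of the fixed set of $f_i$. Some $f_j$ moves $c$, and Theorem \ref{t:SK} applied to $f_j$ would give $f_i=\id$ near $c$, which is absurd.

Hence there are a $\CC^1$ vector field $\nu=\nu_J$ on $[a,b)$, positive on $J$, and a linear form $\tau_J$ of norm $1$ such that
$$f^k=\exp(\tau_J(k)\nu)\quad\text{on }J,\qquad k\in\Z^d.$$
The line $\R\tau_J$ is the \emph{slope} of $J$. The next bounds are a variant of \cite[Lemma 4]{Ey1}.

\begin{lemma}\label{l:C1}
On $J$ we have $|D\nu|\lesssim1$ and $\nu\asymp\max_i|f_i-\id|\lesssim\dist(\cdot,\partial J)$. If $|\tau_J(k)|\le T$, then
$$|\log Df^k|\lesssim|\tau_J(k)|,\qquad |f^k-\id|\asymp|\tau_J(k)|\,\nu .$$
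\end{lemma}

\begin{proof}
Write $\phi^s=\exp(s\nu)$, and choose $g=\phi^t$ among the $f_i^{\pm1}$ with $-1\le t\le-1/\sqrt d$. Let $y=\phi^s(x)\in[g(x),x]$. Since $\phi^s$ commutes with $g^n$,
$$\frac{\nu(y)}{\nu(x)}=D\phi^s(x)=D\phi^s(g^n(x))\,\frac{Dg^n(x)}{Dg^n(y)} .$$
The first factor tends to $Dg(a)^{s/t}$ as $n\to\infty$. The logarithm of the second is bounded by the total variation of $\log Dg$. So $\nu\asymp\nu(x)$ on $[g(x),x]$, and $|t|=\int_{g(x)}^x dy/\nu$ gives $\nu(x)\asymp x-g(x)$.

Differentiating $\nu\circ g=Dg\cdot\nu$ gives $D\nu\circ g-D\nu=\nu\,D^2g/Dg$. Summing along the orbit of $x$, we get $|D\nu(x)-D\nu(a)|\lesssim x-a$, while $D\nu(a)=t^{-1}\log Dg(a)$. Thus $|D\nu|\lesssim1$. The other assertions follow from $\log D\phi^s=\int_0^sD\nu\circ\phi^u\,du$ and $\nu\circ\phi^s=D\phi^s\cdot\nu$.
\end{proof}

A point is \emph{flat} if all the $f_i-\id$ vanish to infinite order there. A \emph{block} is a connected component of the set of nonflat points of $[0,1]$. The common fixed points in a block are isolated.

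\begin{lemma}\label{l:slope}
All the components contained in a block have the same slope, called the slope of the block. The slope of the block of $x$ is a continuous function on the open set of pairs $(f,x)\in\RR\times[0,1]$ such that $x$ is not flat.
\end{lemma}

\begin{proof}
Let $c$ be a nonflat common fixed point. If some $Df_i(c)\ne1$, put $\ell(k)=\log Df^k(c)$. Otherwise put $\ell(k)=D^lf^k(c)$, where $l\ge2$ is minimal such that this is not identically zero. Then $\ell$ is a nonzero homomorphism. On a given side of $c$, the function $f^k-\id$ has the same sign near $c$ for all $k$ with $\ell(k)>0$. So $\ell$ spans the slope of each adjacent component.

For continuity, we can now replace $x$ by a nearby point which is not fixed by $f$. Then $\tau_J(k)>0$ if and only if $f^k(x)>x$. These conditions are open in $f$, and they determine the unit form $\tau_J$.
\end{proof}

Let $B$ be a block. The action which equals $f$ on $B$ and is trivial elsewhere is smooth, and its norms are at most those of $f$. Working with this action, we may use interpolation on $B$ with constants independent of $B$. We let $\tau$ be one of the two unit forms spanning the slope of $B$.

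The next lemma adapts Herman's use of the Schwarzian derivative \cite{He}; compare \cite{Ey3} for flows on the half-line.

\begin{lemma}\label{l:schwarz}
If $k\ne0$, $|\tau(k)|\le T$ and $r\ge1$, then $|D^rf^k|\lesssim|k|^{(r-1)/2}$ on $B$.
\end{lemma}

\begin{proof}
We argue by induction on $r$, for all $T$ at once. For $r=1$, Lemma \ref{l:C1} gives $Df^k\asymp1$. Assume the bound up to order $r$.

Join $0$ to $k$ by a lattice path $k^0,\dots,k^n$ with unit steps and $n\lesssim|k|$, which stays within a distance depending only on $d$ of the segment $[0,k]$. Then $|\tau(k^j)|\lesssim1$ and $|k^j|\lesssim|k|$. The chain rule for the Schwarzian derivative reads
$$Sf^k=\sum_{j<n}\bigl(Sf^{k^{j+1}-k^j}\circ f^{k^j}\bigr)\,\bigl(Df^{k^j}\bigr)^2 .$$
By induction, $|D^iSf^k|\lesssim|k|^{1+i/2}$ for $i\le r-1$.

The function $u=(Df^k)^{-1/2}$ satisfies $|D^iu|\lesssim|k|^{i/2}$ for $i\le r-1$, as well as $D^2u=-\frac12 Sf^k\cdot u$. Hence $|D^{r+1}u|\lesssim|k|^{(r+1)/2}$, and interpolation gives $|D^ru|\lesssim|k|^{r/2}$. Since $Df^k=u^{-2}$ and $u\asymp1$, this is the bound at order $r+1$.
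\end{proof}

\subsection{Approximate generators}

From now on we use two real parameters $\omega,Q\ge10d$, and we put
$$\delta=Q^{-\omega}.$$
Given a unit form $\tau$, call $k\in\Z^d$ \emph{admissible} if
$$|k|\le3Q\qquad\text{and}\qquad\delta\le|\tau(k)|\le2/Q .$$
For such $k$, for any $f\in\DD^d$ and for an integer $M\ge1$, define
\begin{equation}\label{e:xi}
\xi_{k,M}=\frac{L(\id)}{\tau(k)},\qquad\text{where}\quad
L=\sum_{j=1}^M\frac{(-1)^{j-1}}j\Delta^j,\quad \Delta u=u\circ f^k-u .
\end{equation}
This is a smooth vector field vanishing at $0$ and $1$. Up to normalization, it is an interpolating vector field of $f^k$ in the sense of Gelfreich and Vieiro \cite{GV}.

\begin{lemma}\label{l:generator}
Let $f\in\RR$, let $B$ be a block with slope $\R\tau$, and let $\zeta$ be a convex combination of fields $\xi_{k,M}$ with $k$ admissible and $9\omega\le M\le11\omega$. For $Q$ large, the following hold on $B$.
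\begin{enumerate}[label=\textup{\arabic*.}]
\item $|D^l\zeta|\lesssim Q^{l-1}$ for $l\ge1$.
\item On a component $J\subset B$ with $\tau_J=\pm\tau$, the field $\pm\zeta$ is positive and $\pm\zeta\asymp\nu_J$.
\item $|f^\gamma-\exp(\tau(\gamma)\zeta)|\lesssim|\gamma|\,\delta$ for all $\gamma\in\Z^d$ with $|\tau(\gamma)|\le2$.
\end{enumerate}
\end{lemma}

\begin{proof}
First consider a single field $\xi=\xi_{k,M}$. Put
$$g=f^k,\qquad\theta=|\tau(k)|,\qquad E=Q^{3/5},\qquad\eps=Q^{-2/5},$$
so that $\theta E\le2\eps$ and $\eps^M\le\delta^3$. For pointwise estimates we work on a component $J$. Replacing $\tau$ by $-\tau$ changes $\xi$ into $-\xi$, so we may assume $\tau_J=\tau$.

\smallskip
\emph{Step 1: size of the differences.} We have $|Dg-1|\lesssim\theta$ by Lemma \ref{l:C1}, and $|D^Rg|\lesssim Q^{(R-1)/2}$ by Lemma \ref{l:schwarz}. Interpolate with $R\ge\max(l,10\omega+1)$. Since $\theta\ge Q^{-\omega}$, we obtain
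$$|D^l(g-\id)|\lesssim\theta E^{l-1},\qquad l\ge1 .$$
Set $[u]_r=\max_{1\le l\le r}E^{1-l}\sup_B|D^lu|$. Thus $[\Delta\,\id]_r\lesssim\theta$. The chain rule, the mean value theorem and Lemma \ref{l:C1} give
$$[\Delta u]_r\lesssim\eps\,[u]_{r+1},\qquad|\Delta u|\lesssim\theta\,\nu\,[u]_1 .$$
Consequently, for $1\le j\le2M$,
\begin{equation}\label{e:diff}
[\Delta^j\id]_r\lesssim\theta\eps^{j-1},\qquad|\Delta^j\id|\lesssim\theta\eps^{j-1}\nu .
\end{equation}
So $[\xi]_r\lesssim1$. Moreover $\xi=(g-\id)/\tau(k)+O(\eps\nu)$, hence $\xi\asymp\nu$ for $Q$ large. This proves 1 and 2.

\smallskip
\emph{Step 2: $\xi$ is almost invariant and almost generates $g$.} For a function $v$ of a real variable, define $Lv$ as in \eqref{e:xi}, with the difference $v(s+1)-v(s)$ in place of $\Delta$. Then $Lv=v'$ for polynomials of degree at most $M$. In general, therefore,
\begin{equation}\label{e:newton}
Lv(s)=v'(s)+O\Bigl(\sup_{[s,s+M]}|v^{(M+1)}|\Bigr).
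\end{equation}
Fix $x\in J$, and let $P(s)=\sum_{j=0}^{2M}\binom sj\Delta^j\id(x)$, so that $P(j)=g^j(x)$ for $0\le j\le2M$. By \eqref{e:diff}, $|P^{(j)}|\lesssim\theta\eps^{j-1}\nu(x)$ on $[0,2M]$ for $j\ge1$. By Lemma \ref{l:C1}, for $Q$ large, $P$ maps this interval into $J$ and $\nu\circ P\asymp\nu(x)$. If $[u]_{M+1}\lesssim1$, the chain rule gives
\begin{equation}\label{e:uP}
|(u\circ P)^{(M+1)}|\lesssim\theta\eps^M\nu(x).
\end{equation}
So $Lu(x)=Du(x)P'(0)+O(\theta\eps^M\nu(x))$ by \eqref{e:newton}. Apply this to $u=\id$ and to $u=f_i$. Since $f_i$ commutes with $g$, we have $Lf_i=L(\id)\circ f_i$. We conclude that
\begin{equation}\label{e:inv}
\xi\circ f_i=Df_i\cdot\xi+O(\eps^M\nu).
\end{equation}

Next, for $0\le j\le M$, the function $g^j(P(s))-P(s+j)$ vanishes at $s=0,\dots,M$. By \eqref{e:uP}, it is $O(\theta\eps^M\nu(x))$ on $[0,1]$. Together with \eqref{e:newton}, this gives
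$$\tau(k)\,\xi(P(s))=P'(s)+O(\theta\eps^M\nu(x)),\qquad0\le s\le1 .$$
Dividing by $\xi(P(s))$ and integrating, we find
\begin{equation}\label{e:time}
\int_x^{g(x)}\frac{dy}{\xi(y)}=\tau(k)+O(\theta\eps^M).
\end{equation}

\smallskip
\emph{Step 3: identification of the times.} Fix $x_0\in J$ and put
$$\psi(t)=\int_{x_0}^{\exp(t\nu)(x_0)}\frac{dy}{\xi(y)}\;-\;t .$$
By \eqref{e:time}, $\psi(t+\theta)-\psi(t)=O(\theta\eps^M)$ for all $t$. By \eqref{e:inv}, the function $t\mapsto\psi(t+\tau_i)-\psi(t)$ has derivative $O(\eps^M)$, where $\tau_i$ is the $i$th coordinate of $\tau$. Its average over $[t,t+\theta]$ equals
$$\frac1\theta\int_t^{t+\tau_i}\bigl(\psi(v+\theta)-\psi(v)\bigr)\,dv=O(\eps^M).$$
So this function is $O(\eps^M)$ everywhere. Adding up, $\psi(t+\tau(\gamma))-\psi(t)=O(|\gamma|\eps^M)$ for all $\gamma\in\Z^d$. In other words, the flow of $\xi$ takes time $\tau(\gamma)+O(|\gamma|\eps^M)$ to go from a point of $J$ to its image by $f^\gamma$. As $|\xi|\lesssim1$,
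\begin{equation}\label{e:flow}
|f^\gamma-\exp(\tau(\gamma)\xi)|\lesssim|\gamma|\eps^M .
\end{equation}

\smallskip
\emph{Step 4: convex combinations.} Let $\xi'=\xi_{k',M'}$ be another of our fields, and put $v(s)=\exp(s\tau(k')\xi)(x)$. By \eqref{e:flow}, $f^{jk'}(x)=v(j)+O(Q\delta^3)$ for $0\le j\le M'$. By Step 1, $|v^{(M'+1)}|\lesssim|\tau(k')|\eps^{M'}$. So \eqref{e:newton} gives
$$\xi'(x)=\xi(x)+O(\eps^{M'})+O\bigl(Q\delta^3/|\tau(k')|\bigr)=\xi(x)+O(\delta).$$
Hence $\zeta=\xi+O(\delta)$, and 3 follows from \eqref{e:flow} and Gronwall's lemma.
\end{proof}

\subsection{Rational and irrational models}

For each $k\in\Z^d$, choose a continuous function $c_k(\omega,Q,\R\tau)\in[0,1]$ which vanishes unless $k$ is admissible, and which equals $1$ when $|k|\le2Q$ and $2\delta\le|\tau(k)|\le1/Q$. Put $\sigma=\sum_kc_k$. This sum is locally finite, hence continuous.

\begin{lemma}\label{l:dirichlet}
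If $\sigma<1$, there is a primitive vector $p\in\Z^d$, unique up to sign, such that $|p|\le Q^d$ and
$$\bigl|\tau-p/|p|\bigr|\le Q\delta$$
for a suitable choice of the sign of $\tau$. The line $\R p$ is locally constant on the set $\{\sigma<1\}$.
\end{lemma}

\begin{proof}
Assume that $|\tau_1|$ is the largest of the $|\tau_i|$. For $i\ge2$, Dirichlet's theorem gives integers $|a_i|\le q_i\le Q$, with $q_i\ge1$, such that $|q_i\tau_i/\tau_1-a_i|<1/Q$. The vector $k=q_ie_i-a_ie_1$ satisfies $|k|\le2Q$ and $|\tau(k)|\le1/Q$. Since $c_k<1$, we have $|\tau(k)|<2\delta$.

So $\tau/\tau_1$ is within $2d\delta$ of $(1,a_2/q_2,\dots,a_d/q_d)$. Clearing denominators gives $p$. Two distinct lines spanned by integral vectors of norm at most $Q^d$ make an angle at least $Q^{-2d}$, which is much larger than $Q\delta$. This gives uniqueness and local constancy.
\end{proof}

For each rational line, fix once and for all a primitive generator $p$ and a vector $h\in\Z^d$ such that $p\cdot h=1$ and $|h|\le(d+1)|p|$. Such an $h$ exists because $p^\perp$ contains $d-1$ independent integral vectors of norm at most $|p|$. When $\sigma<1$, we always give $\tau$ the sign prescribed by Lemma \ref{l:dirichlet}.

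When $\sigma>0$, let $n_\omega=\lfloor10\omega\rfloor$ and $t_\omega=10\omega-n_\omega$, and set
$$\zeta=\frac1\sigma\sum_kc_k\bigl((1-t_\omega)\,\xi_{k,n_\omega}+t_\omega\,\xi_{k,n_\omega+1}\bigr).$$

\begin{definition}\label{d:model}
Let $f\in\DD^d$, not necessarily in $\RR$, and let $\chi\colon[0,1]\to[0,1]$ be smooth. The \emph{model} associated with $(\omega,Q,\R\tau,\chi,f)$ is the commuting tuple $F=(F_1,\dots,F_d)$ given as follows.
\begin{enumerate}[label=(\alph*)]
\item If $\sigma\ge1$, then $F_i=\exp(\tau_i\chi\zeta)$.
\item If $2/3\le\sigma<1$, then $F_i=\exp(\tau_i'\chi\zeta)$, where $\tau'=(3\sigma-2)\tau+(3-3\sigma)\,p/|p|$.
\item If $\sigma\le2/3$, then $F_i=H^{p_i}$, where $\mu=\max(3\sigma-1,0)$ and
$$H=\mu\exp(\chi\zeta/|p|)+(1-\mu)H_0,\qquad H_0=\id+\chi\cdot(f^h-\id).$$
\end{enumerate}
In case (c), the first term of $H$ is omitted if $\mu=0$, and the model is defined only if $DH_0>0$.
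\end{definition}

Formula (a) does not depend on the sign of $\tau$, and the formulas match at $\sigma=1$ and at $\sigma=2/3$. So the model is defined on an open set of parameters, and is continuous there. It remains defined if $\chi$ is multiplied by a constant in $[0,1]$, and it is trivial if $\chi=0$. If $\chi$ is a sum of functions supported in intervals with disjoint interiors, the model is the product of the corresponding models, which are supported in those intervals.

\begin{lemma}\label{l:model}
Let $f\in\RR$, and let $B$ be a block with slope $\R\tau$. Assume that $\chi$ is supported in $B$, that $|D^l\chi|\lesssim Q^l$ for all $l$, and that $\max_i|f_i-\id|\lesssim\delta$ at the points of $B$ where $\chi\ne1$. Then, for $Q$ large, the model $F$ is defined, it is nontrivial unless $\chi=0$, and on $B$ we have
$$|F_i-f_i|\lesssim Q^{2d+1}\delta,\qquad|D^lF_i|\lesssim Q^{3dl}.$$
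\end{lemma}

\begin{proof}
Suppose first that $\sigma>0$. By Lemmas \ref{l:C1} and \ref{l:generator},
$$|\chi\zeta-\zeta|\lesssim\delta,\qquad|D(\chi\zeta)|\lesssim1,\qquad|D^l(\chi\zeta)|\lesssim Q^{2(l-1)}\quad(l\ge2).$$
For $|t|\le1$, the logarithm of the derivative of $\exp(t\chi\zeta)$ is the integral of $D(\chi\zeta)$ along the flow. It is therefore $O(|t|)$, and differentiating it gives, by induction, $|D^l\exp(t\chi\zeta)|\lesssim Q^{2(l-1)}$. In cases (a) and (b), the times used differ from the $\tau_i$ by at most $Q\delta$. So Lemma \ref{l:generator} and Gronwall's lemma give $|F_i-f_i|\lesssim Q\delta$.

Consider case (c), and put $n=|p|\le Q^d$. Then $\tau(h)=1/n+O(Q^{d+1}\delta)\asymp1/n$. By Lemma \ref{l:C1}, $|\log Df^h|\lesssim1/n$, and
$$DH_0=(1-\chi)+\chi Df^h+O(Q\delta/n).$$
So the model is defined for $Q$ large. Using Lemmas \ref{l:schwarz} and \ref{l:generator}, we see that $H_0$ satisfies the following three bounds, and so does $\exp(\chi\zeta/n)$ when $\mu>0$. Hence they hold for $H$:
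$$|\log DH|\lesssim1/n,\qquad|H-f^h|\lesssim Q^{d+1}\delta,\qquad|D^lH|\lesssim Q^{2d(l-1)} .$$
The map $H^{-1}$ satisfies the same bounds, with $f^{-h}$ in place of $f^h$.

For $0\le j\le n$, we have $\log DH^j=\sum_{i<j}\log DH\circ H^i$. This sum is bounded, and differentiating it gives $|D^lH^j|\lesssim(nQ^{2d})^{l-1}$ by induction on $l$. A telescoping sum gives $|H^j-f^{jh}|\lesssim nQ^{d+1}\delta$. The same holds for $-n\le j\le0$. Finally,
$$|\tau(p_ih)-\tau_i|\lesssim Q^{2d+1}\delta,$$
so $|f^{p_ih}-f_i|\lesssim Q^{2d+1}\delta$ by Lemma \ref{l:C1}. This proves the estimates.

If $\chi\ne0$, then $\chi$ is positive at some point of a component. There $\zeta\ne0$ when $\sigma>0$, and in case (c) the maps averaged in $H$ move this point in the same direction. So $F$ is nontrivial.
\end{proof}

\subsection{Cutting at the almost flat points}

An action may have infinitely many blocks, with unrelated slopes. We now keep finitely many of them, in a continuous way.

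Let $\kappa(x)=\min(1,\max(0,x))$. Fix a smooth function $\beta\ge0$ supported in $[-1,1]$ with $\sum_{j\in\Z}\beta(x-j)=1$. For $j\ge0$, put $\chi_j(x)=\beta(Qx-j)$, and let $I_j$ be the image of $[(j-1)/Q,(j+1)/Q]$ under $\kappa$. The $\chi_j$ form a partition of unity on $[0,1]$. The support of $\chi_j$ lies in $I_j$, and $\chi_j=0$ for $j\ge Q+1$.

A \emph{datum} is a tuple $y=(\omega,Q,(A_j)_{j\ge0},f)$ with $\omega,Q\ge10d$ and $f\in\DD^d$, such that:
\begin{itemize}
\item $A_j$ is the orthogonal projection of $\R^d$ onto a line, multiplied by a \emph{weight} $w_j$ with $0\le w_j\le\kappa(Q+2-j)$;
\item the matrices $A_j$ and $A_{j+1}$ are linearly dependent.
\end{itemize}
A \emph{run} of $y$ is a maximal set of consecutive indices with positive weights. A run has a well-defined line, and a cutoff $\sum w_j\chi_j$, where the sum is over the run. Hence it has a model, if the latter is defined. The cutoffs of distinct runs are supported in intervals with disjoint interiors.

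Let $\YY$ be the set of data for which the models of all runs are defined, with the product topology. Let $\Theta(y)\in\RR$ be the product of these models.

We abbreviate ``absolute (neighborhood) retract for metrizable spaces'' to AR (ANR), and refer to \cite{Hu} for their basic properties.

\begin{lemma}\label{l:data}
The space $\YY$ is an ANR, and $\Theta\colon\YY\to\RR$ is continuous and homotopic to a constant map.
\end{lemma}

\begin{proof}
Let $(y_n)$ be a sequence of data converging to $y\in\YY$. After extraction, all the $y_n$ have the same runs, and the line of each run converges. The cutoff of such a run converges to the sum of the cutoffs of some runs of $y$, possibly none, and these all have the limit line. The model of this sum and this line is thus defined, and it is the product of the models of those runs. Since models are defined on an open set and are continuous, $y_n\in\YY$ for $n$ large, and $\Theta(y_n)\to\Theta(y)$.

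So $\Theta$ is continuous, and $\YY$ is open in the space of data. Locally, that space is the product of a closed semialgebraic set, which can be triangulated, and of $\DD^d$, which is a convex subset of a Fr\'echet space. Hence $\YY$ is an ANR. Multiplying all the weights by a factor which decreases from $1$ to $0$ deforms $\Theta$ to a constant map.
\end{proof}

\begin{proposition}\label{p:approx}
There is a continuous map $y\colon(0,1]\times\RR\to\YY$ such that
$$\sup_{f\in\RR}\dist\bigl(\Theta(y(t,f)),f\bigr)\longrightarrow0\qquad\text{as }t\to0 .$$
\end{proposition}

\begin{proof}
For $f\in\RR$, put
$$v(x)=\sum_{l\ge0}2^{-l}\min\bigl(1,\max_i|D^l(f_i-\id)(x)|\bigr).$$
This is continuous in $(f,x)$, and it vanishes exactly at the flat points. Given $\omega$ and $Q$, define the weights
\begin{equation}\label{e:weights}
w_j=\kappa(Q+2-j)\;\kappa\bigl(\delta^{-1}\min_{I_j}v-1\bigr).
\end{equation}
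If $w_j>0$, then $I_j$ lies in a block, and we let $A_j$ be $w_j$ times the projection onto the slope of this block. Otherwise $A_j=0$. Since $I_j$ meets $I_{j+1}$, this defines a datum. It depends continuously on $(\omega,Q,f)$ by Lemma \ref{l:slope}.

If $w_j<1$ and $j<Q+1$, then $v<2\delta$ at some point of $I_j$. For $Q$ large, all the derivatives of the $f_i-\id$ of order at most $\lceil\omega\rceil$ are $O(\delta)$ at that point. By Taylor's formula,
\begin{equation}\label{e:small}
\max_i|f_i-\id|\lesssim\delta+Q^{-\lceil\omega\rceil}\lesssim\delta\quad\text{on }I_j .
\end{equation}
Given a block $B$, let $\chi$ be the sum of the $w_j\chi_j$ with $I_j\subset B$. By \eqref{e:small}, it satisfies the hypotheses of Lemma \ref{l:model}. So for $Q$ large our datum lies in $\YY$, and its image $F$ under $\Theta$ satisfies the estimates of that lemma on every block. Outside the blocks, $F_i-\id$ and $f_i-\id$ are flat. Thus
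$$\|F_i-f_i\|_0\lesssim Q^{2d+1-\omega},\qquad\|F_i-f_i\|_{2r}\lesssim Q^{6dr}.$$
Take $r=\lfloor\omega/10d\rfloor$. Since $2d+1+6dr\le0.9\,\omega$, interpolation gives
$$\|F_i-f_i\|_r\lesssim Q^{-\omega/20}\le Q^{-1/2}.$$

Therefore, as soon as $Q$ exceeds a threshold which is locally bounded in $(\omega,f)$, the datum lies in $\YY$ and $\|F_i-f_i\|_r\le1/\omega$. Using a partition of unity on $[10d,\infty)\times\RR$, choose a continuous function $Q(\omega,f)$ above this threshold. It remains to set $\omega=10d/t$.
\end{proof}

We can now apply the following criterion \cite{Ha}, \cite[Chapter IV]{Hu}.

\begin{theorem}[Hanner]
Let $X$ be a metrizable space. Suppose that, for every open cover $\UU$ of $X$, the identity of $X$ is homotopic to a map which factors through an ANR, by a homotopy each of whose tracks lies in a member of $\UU$. Then $X$ is an ANR.
\end{theorem}

\begin{proposition}\label{p:AR}
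The space $\RR$ is an AR.
\end{proposition}

\begin{proof}
Put $h_t(f)=\Theta(y(t,f))$ for $t>0$, and $h_0=\id$. This is a homotopy by Proposition \ref{p:approx}, and $h_1$ is null-homotopic by Lemma \ref{l:data}. So $\RR$ is contractible.

Given an open cover $\UU$, choose a continuous function $t\colon\RR\to(0,1]$ so small that each path $(h_s(f))_{0\le s\le t(f)}$ lies in a member of $\UU$. The map $f\mapsto h_{t(f)}(f)$ factors through $\YY$. So $\RR$ is an ANR, and a contractible ANR is an AR.
\end{proof}

Since $\RR$ is closed in $\DD^d$, it is a retract of $\DD^d$. It is also separable and completely metrizable.

\subsection{The Hilbert space topology}

Let $\mathbf I$ be the Hilbert cube. We use the following characterization \cite{To}.

\begin{theorem}[Toru\'nczyk]\label{t:To}
Let $X$ be a separable, completely metrizable AR. Suppose that, for every open cover $\UU$ of $X$, every continuous map $\N\times\mathbf I\to X$ is $\UU$-close to a continuous map which sends the sets $\{n\}\times\mathbf I$ to a discrete family of subsets of $X$. Then $X$ is homeomorphic to $\ell^2$.
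\end{theorem}

We will separate compact sets by conjugating them with rapidly oscillating diffeomorphisms. This has no effect on the trivial action, so we first move away from it.

\begin{lemma}\label{l:avoid}
For every $\eta>0$, there is a continuous map $\RR\to\RR$ which moves each point by at most $\eta$ and whose image does not contain the trivial action.
\end{lemma}

\begin{proof}
We modify the proof of Proposition \ref{p:approx}. Let $V$ be the minimum of $v$ on $I_0\cup\dots\cup I_4$. Multiply the weights $w_2,w_3,w_4$ in \eqref{e:weights} by $\kappa(V/\delta-2)$. This factor is less than $1$ only if $V<3\delta$, and then \eqref{e:small} holds on $I_0\cup\dots\cup I_4$. So all the estimates remain valid.

If $V\le2\delta$, the resulting action $F$ is trivial on $I_3$. We then compose $F_1$ with $\exp((2\delta-V)\chi_3)$, which is supported in $I_3$ and is $O(\delta Q^r)$-close to the identity in class $\CC^r$. The new tuple still commutes and depends continuously on $f$. It is nontrivial if $V<2\delta$, because of this last modification. It is nontrivial if $V\ge2\delta$, by Lemma \ref{l:model}, because $w_0>0$. Now take $\omega$ large, and $Q=Q(\omega,f)$ as before.
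\end{proof}

\begin{proof}[Proof of Theorem A]
By Proposition \ref{p:AR}, only the hypothesis of Theorem \ref{t:To} remains to be checked. Let $\Phi\colon\N\times\mathbf I\to\RR$ be continuous and let $\UU$ be an open cover. Choose a $1$-Lipschitz function $e\colon\RR\to(0,1]$ such that each closed ball with center $f$ and radius $e(f)$ lies in a member of $\UU$.

Fix $n$. For $z\in\mathbf I$, put
$$e_z=e(\Phi(n,z)),\qquad s_z=4+\log_2(1/e_z),\qquad l_z=\lceil s_z\rceil+1 .$$
By Lemma \ref{l:avoid}, there is a continuous family of nontrivial actions $f(z)$ with $\dist(f(z),\Phi(n,z))\le e_z/4$. For $N$ large, let $\Phi'(n,z)$ be the conjugate of $f(z)$ by
$$\psi(x)=x+N^{-s_z}\,b(x)\sin Nx,\qquad b(x)=x(1-x).$$
As $N\to\infty$, the map $\psi$ tends to the identity in class $\CC^r$ for $r\le s_z-1$, uniformly in $z$. The remaining terms of the metric add up to at most $e_z/4$. So $\dist(\Phi'(n,z),\Phi(n,z))\le e_z$ for $N$ large.

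We claim that the $\CC^{l_z}$ norm of $\Phi'(n,z)$ tends to infinity with $N$, uniformly in $z$. Otherwise, there are sequences $N_j\to\infty$ and $z_j\to z$ along which $l_{z_j}=l$ is constant and these norms are bounded. Choose $i$ and $x_0\in(0,1)$ such that $g=f_i(z)$ satisfies $Dg(x_0)\ne1$. Put $g_j=f_i(z_j)$, $G_j=\psi_j\circ g_j\circ\psi_j^{-1}$ and $a_j=N_j^{-s_{z_j}}$.

Differentiate $G_j\circ\psi_j=\psi_j\circ g_j$ exactly $l$ times, and divide by $a_jN_j^l$, which tends to infinity. Apart from the two terms containing $D^l\psi_j$, all terms are $O(1+a_jN_j^{l-1}+a_j^2N_j^l)$ before division, so they disappear in the limit. Also $DG_j\circ\psi_j\to Dg$. Writing $S=D^l\sin$, we obtain, uniformly in $x$,
$$Dg(x)\,b(x)\,S(N_jx)-Dg(x)^l\,b(g(x))\,S(N_jg_j(x))\longrightarrow0 .$$
Put $x=x_0+u/N_j$ and extract a subsequence. The limit is an equality between two nonzero sinusoidal functions of $u$, with frequencies $1$ and $Dg(x_0)\ne1$. This contradiction proves the claim.

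Now choose $N=N(n)$ inductively, so that the $\CC^{l_z}$ norm of $\Phi'(n,z)$ exceeds both $n$ and the $\CC^{l_z}$ norms of all $\Phi'(n',z')$ with $n'<n$. The compact sets $\Phi'(\{n\}\times\mathbf I)$ are then disjoint.

Suppose that a sequence $\Phi'(n_j,z_j)$ with $n_j\to\infty$ converges. Since $e(\Phi(n_j,z_j))\ge\frac12e(\Phi'(n_j,z_j))$, the corresponding orders $l_{z_j}$ are bounded. But the norms of these orders tend to infinity, which is impossible. So our compact sets form a locally finite disjoint family, that is, a discrete one.
\end{proof}

\subsection{Actions of other groups}

This section proves Theorem B. It uses three known results.
\begin{itemize}
\item
Thompson's group $F$ embeds in $\DD$, with an action topologically conjugate to the standard one \cite{GS}. Its derived subgroup $F'$ is simple and nonabelian, and contains nontrivial elements supported in any given interval \cite{CFP}.
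\item
The group of compactly supported $\CC^\infty$ diffeomorphisms of an open interval is simple \cite{Ep,Ma}.
\item
Let $a,b$ be increasing $\CC^1$ diffeomorphisms of a compact interval, with no common interior fixed point, such that $aba^{-1}=b^2$ and $b\ne\id$. Then their action on the interior is topologically conjugate to that of $y\mapsto2y$ and $y\mapsto y+1$ on $\R$, so it is minimal. Moreover, $a$ has derivative $2$ at its interior fixed point \cite{BMNR}.
\end{itemize}

The first lemma is an application of Thurston's stability argument \cite{Th}.

\begin{lemma}\label{l:thurston}
Let $\rho_j$ be a convergent sequence in $\Hom(F,\DD^1)$, and let $L_j$ be closed intervals invariant under $\rho_j(F')$. Assume that $\sup_{L_j}|D\rho_j(\gamma)-1|\to0$ for every $\gamma\in F'$. Then $\rho_j(F')$ is trivial on $L_j$ for $j$ large.
\end{lemma}

\begin{proof}
Fix $c\ne1$ in $F'$. It is a product of commutators of elements of $F'$, each of which is a product of $F'$-conjugates of $c^{\pm1}$. Let $\eta_j=\sup_{L_j}|\rho_j(c)-\id|$. Each of these finitely many elements moves the points of $L_j$ by $O(\eta_j)$. For diffeomorphisms $u,v$ of $L_j$,
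$$\|[u,v]-\id\|_0=\|u\circ v-v\circ u\|_0\le\|Du-1\|_0\|v-\id\|_0+\|Dv-1\|_0\|u-\id\|_0 .$$
So $\eta_j=o(\eta_j)$, and $\eta_j=0$ for $j$ large. We conclude by simplicity.
\end{proof}

The hypothesis on the derivatives holds when the lengths of the $L_j$ tend to $0$, by the mean value theorem. It also holds when $L_j$ converges to an interval on which the limit action of $F'$ is trivial. Thus the condition ``$\rho(F')$ is nontrivial'' is open and closed. Moreover, for each $\rho$, the set of points moved by $\rho(F')$ has finitely many connected components.

\begin{proof}[Proof of Theorem B]
\emph{Construction of the group.} Fix a compact interval $I\subset(0,1)$. Choose nontrivial elements $c,c'\in F'$, supported in the interior of $I$ and in the complement of $I$ respectively. Choose intervals $L_0\subset L_1$ inside $I$ and $g,t\in\DD$ as follows. The map $g$ is supported in $L_1$ and $g(L_0)\cap L_0=\emptyset$. The map $t$ is supported in $I$, and the intervals $t^m(L_1)$, $m\in\Z$, are disjoint.

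Identify the interior of $L_0$ with $\R$ by a coordinate $y$ such that $|y|=\exp(\exp(1/\dist(\cdot,\partial L_0)))$ near the ends. The fields $\partial_y$ and $y\partial_y$ extend smoothly by zero. So $\phi^s(y)=2^sy$ and $b(y)=y+1$ define elements of $\DD$ supported in $L_0$. The commutators $a^s=[\phi^s,g]$ form a flow, and $a=a^1$ satisfies $aba^{-1}=b^2$. By simplicity, $c$ is a product of conjugates of $b^{\pm1}$ by finitely many diffeomorphisms $g_1,\dots,g_q$ supported in $I$.

For each $n\ge1$, choose a finite partition of unity on $K$ whose supports have diameter at most $1/n$. Enumerate all these functions as $\lambda_1,\lambda_2,\dots$. Let $V_m$ be the support of $\lambda_m$, and let $\mathcal M_n$ be the set of indices of the $n$th partition. If the integers $k_m$ grow fast enough, the product with disjoint supports
$$w(z)=\prod_{m\ge1}t^m\,\phi^{\lambda_m(z)/k_m}\,t^{-m}$$
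defines a continuous map $w\colon K\to\DD$. This way of storing a sequence in one diffeomorphism is used in \cite{CF}.

Let $\Gamma$ be the group of continuous maps $K\to\DD$ generated by $w$ and by the constant maps given by $F,a,b,g,t,g_1,\dots,g_q$. It is finitely generated, and it contains
$$u_m=[t^{-m}wt^m,g]=a^{\lambda_m/k_m}.$$
The following relations hold in $\Gamma$, because they hold at each point of $K$.
\begin{enumerate}[label=(\arabic*)]
\item The generators outside $F$ commute with $c'$.
\item Each $u_m$ commutes with $a$, and $\prod_{m\in\mathcal M_n}u_m^{k_m}=a$ for all $n$.
\item If $V_m\cap V_{m'}=\emptyset$, then $u_{m'}$ commutes with all conjugates of $u_m$.
\end{enumerate}
Let $\UU\subset\Hom(\Gamma,\DD^1)$ be the open and closed set where $F'$ acts nontrivially. Evaluation gives a continuous map $s\colon K\to\Hom(\Gamma,\DD)$ with values in $\UU$. It suffices to construct a continuous map $\pi\colon\UU\to K$ with $\pi\circ s=\id$. Restricting $\pi$ to $\CC^r$ actions then gives the theorem for every $r$.

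\smallskip
\emph{A minimal interval.} Let $\rho\in\UU$. Among the connected components of the complement of the fixed set of $\rho(\Gamma)$, finitely many carry a nontrivial action of $F'$. Let $J=J(\rho)$ be the leftmost of these. We show that $\Gamma$ acts minimally on $J$.

Let $N$ be the normal closure of $F'$ in $\Gamma$, and consider the connected components of the set of points moved by $\rho(N)$. Finitely many of them carry a nontrivial action of $F'$. By simplicity, these are exactly the ones on which $c'$ acts nontrivially. They are permuted by $F$, and also by the other generators because of (1). As the order is preserved, each of them is invariant. So $J$ is one of them, and $\rho(N)$ has no fixed point in $J$.

Now $N$ lies in the normal closure of $b$. Hence every orbit in $J$ contains a point moved by $\rho(b)$. By the result of \cite{BMNR} quoted above, such a point lies in an open interval on which $\langle a,b\rangle$ acts minimally. So every invariant closed subset of $J$ is open, and the action on $J$ is minimal. The same result provides a fixed point $x\in J$ of $\rho(a)$ with derivative $2$.

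\smallskip
\emph{Definition of $\pi$.} A $\CC^1$ diffeomorphism of $[0,1]$ has finitely many fixed points with a given derivative different from $1$. So these points are fixed by every increasing diffeomorphism which commutes with it. By (2), each $\rho(u_m)$ therefore fixes $x$, and for each $n$ there is $m(n)\in\mathcal M_n$ with $D\rho(u_{m(n)})(x)\ne1$.

Call $m$ \emph{active} if $\rho(u_m)$ is nontrivial on $J$. In particular, each $m(n)$ is active. If $V_m\cap V_{m(n)}=\emptyset$, then by (3) all conjugates of $u_m$ fix $x$. So $\rho(u_m)$ fixes the orbit of $x$, which is dense in $J$, and $m$ is not active.

Thus $V_m$ meets every $V_{m(n)}$ whenever $m$ is active. In particular, the sets $V_{m(n)}$ meet pairwise, and they converge to a point of $K$. This is the unique point which lies in $V_m$ for all active $m$, and we call it $\pi(\rho)$. If $\rho=s(z)$, every active $m$ satisfies $\lambda_m(z)\ne0$. Hence $\pi(s(z))=z$.

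\smallskip
\emph{Continuity of $\pi$.} Let $\rho_j\to\rho$ in $\UU$. Fix $n$, and let $m=m(n)$ be the index chosen for $\rho$. Take a compact interval $L\subset J(\rho)$ which contains a point moved by $\rho(c)$ and a point moved by $\rho(u_m)$. For $j$ large, $L$ lies in a connected component $(p_j,p_j')$ of the complement of the fixed set of $\rho_j(\Gamma)$, on which both $c$ and $u_m$ act nontrivially.

Every limit point $p$ of $(p_j)$ is fixed by $\rho(\Gamma)$ and lies to the left of $J(\rho)$. So $\rho(F')$ is trivial on $[0,p]$. By Lemma \ref{l:thurston}, $\rho_j(F')$ is trivial on $[0,p_j]$ for $j$ large, which means that $J(\rho_j)=(p_j,p_j')$. Then $m$ is active for $\rho_j$. Both $\pi(\rho_j)$ and $\pi(\rho)$ lie in $V_m$, so their distance is at most $1/n$.
\end{proof}

\end{document}
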